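\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\title[The Farrell-Jones Conjecture for Lie groups]{The Farrell-Jones Conjecture for virtually connected Lie groups and their closed subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Calk}{Calk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\PR}{\mathrm{Pr}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\VCyc}{\mathcal{VC}\mathrm{yc}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
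\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\widetilde}
\newcommand{\dn}{{\downarrow}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\begin{document}

\begin{abstract}
We extend the Farrell-Jones Conjecture from discrete to locally compact groups, with coefficients in dualizable categories. We prove it for all virtually connected Lie groups and all their closed subgroups. For discrete subgroups this specializes to the usual conjecture in $K$- and $L$-theory.
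\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Motivation and summary}

For a discrete group $G$, the Farrell-Jones Conjecture says that the algebraic $K$- and $L$-theory of crossed products by $G$ is determined by the virtually cyclic subgroups. Bartels, Farrell and L\"uck~\cite{BFL} proved it for cocompact lattices in virtually connected Lie groups. Kammeyer, L\"uck and R\"uping~\cite{KLR} extended this to all lattices, building on~\cite{BLRR,We}. Bunke, Kasprowski and Winges~\cite{BKW} then allowed coefficients in $\infty$-categories. For general discrete subgroups there are injectivity results of Kasprowski~\cite{Ka}.

None of these theorems says anything about the Lie group itself. In operator $K$-theory, by contrast, the Baum-Connes Conjecture makes sense for every locally compact group, and for almost connected groups it is known with trivial coefficients~\cite{CEN}. On the algebraic side, Bartels and L\"uck~\cite{BL} have treated reductive $p$-adic groups. We know of no Farrell-Jones theorem for groups of positive dimension.

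In this paper we prove such a theorem, with arbitrary coefficients. It holds for the Lie group and passes to all closed subgroups, so that the lattice theorems become special cases. The proof does not use any earlier case of the conjecture.

\subsection{Statement of results}

Let $G$ be a locally compact group. Our coefficients are \emph{dualizable $G$-categories}, i.e., dualizable stable $\infty$-categories with an action of the convolution category $\Sh(G)$ of sheaves of spectra on $G$. Examples are $\Sh(Y)$ for a locally compact $G$-space $Y$ and, for discrete $G$, the derived category of an additive $G$-category. A \emph{localizing invariant} assigns a spectrum to each dualizable $G$-category, compatibly with exact sequences and filtered colimits.

We call a group \emph{elementary} if it admits a proper continuous homomorphism to $\IR$. Such a group is compact, or an extension of $\IZ$ or $\IR$ by a compact group. The discrete elementary groups form the class $\VCyc_I$ of~\cite{BFL}.

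We say that $G$ satisfies the \emph{continuous Farrell-Jones Conjecture} if every localizing invariant which vanishes on $\Sh(G/V)$ for all closed elementary subgroups $V$ also vanishes on $\Sh(G/G)$. Precise definitions are given in Section~\ref{sec:formulation}.

\begin{theorem}[Closed subgroups of virtually connected Lie groups]\label{the:main}
Let $G$ be a closed subgroup of a virtually connected Lie group or, more generally, of an almost connected second countable locally compact group.

Then $G$ satisfies the continuous Farrell-Jones Conjecture.
\end{theorem}

More generally, the identity component $G^0$ never causes an obstruction.

\begin{theorem}[Reduction to totally disconnected groups]\label{the:td}
A second countable locally compact group $G$ satisfies the continuous Farrell-Jones Conjecture if $G/G^0$ does.
\end{theorem}

Next we spell out what this means for algebraic $K$-theory. If $G$ is a Lie group, the category $\cA^G$ of equivariant objects in a dualizable $G$-category $\cA$ is again dualizable. It therefore has a $K$-theory spectrum in the sense of Efimov~\cite{Ef}. For discrete $G$ this is the $K$-theory of the crossed product. For $\cA=\Sh(Y)$ it is the $K$-theory of $G$-equivariant sheaves on $Y$.

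\begin{theorem}[Algebraic $K$-theory]\label{the:K}
Let $G$ be a closed subgroup of a virtually connected Lie group. Let $f\colon\cA\to\cB$ be a morphism of dualizable $G$-categories. Suppose that $K(\cA^V)\to K(\cB^V)$ is an equivalence for every closed elementary subgroup $V$.

Then $K(\cA^G)\to K(\cB^G)$ is an equivalence.

The same holds for every Lie group $G$ such that $\pi_0(G)$ satisfies the $K$-theoretic Farrell-Jones Conjecture with coefficients in stable $\infty$-categories.
\end{theorem}

For group actions only the isotropy groups matter. Here $\cC(G/V)$ denotes the pullback of $\cC$ to $G/V$.

\begin{corollary}[Actions]\label{cor:actions}
Let $G$ be a closed subgroup of a virtually connected Lie group and $E$ a localizing invariant. Let $\cC$ be a dualizable $G$-category over a finite-dimensional $G$-space $Y$. If $E(\cC(G/V))=0$ for every $G$-map $G/V\to Y$ with $V$ elementary, then $E(\cC)=0$.
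\end{corollary}

The discrete case of Theorem~\ref{the:main} contains the lattice theorem of~\cite{BFL} and needs no condition on the covolume.

\begin{corollary}[Discrete subgroups]\label{cor:discrete}
Let $\Gamma$ be a discrete subgroup of a virtually connected Lie group. Then $\Gamma$ satisfies the $K$- and $L$-theoretic Farrell-Jones Conjecture with coefficients in additive categories and with finite wreath products. In $K$-theory one may take coefficients in stable $\infty$-categories and use the family $\VCyc_I$.
\end{corollary}

\begin{remark}[Scope]
One would like Theorem~\ref{the:main} for all locally compact groups. Theorem~\ref{the:td} reduces this to totally disconnected groups, which we do not settle. We treat $L$-theory only for discrete groups.

For non-discrete groups we state the conjecture as a detection principle rather than through an assembly map. The reason is that elementary subgroups then move in continuous families; see Subsection~\ref{subsec:plane}.
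\end{remark}

\begin{remark}[Sources of the methods]
The formulation is modeled on the going-down principle of Chabert, Echterhoff and Oyono-Oyono~\cite{CEO} and on Meyer-Nest~\cite{MN}. The use of dualizable categories of sheaves for assembly maps and transfers is an idea of Bartels, Efimov and Nikolaus; compare~\cite{KNP,MuN}. Transfers to discs and foliated control go back to Farrell and Jones.

Section~\ref{sec:flows} replaces long thin covers by an argument suggested by Putnam's orbit breaking~\cite{Pu} and by the dimension induction of Kasprowski-R\"uping~\cite{KR}. Section~\ref{sec:two} uses the cone topologies and the Fourier-Sato transform of~\cite{KS}, and Tamarkin's projectors~\cite{Ta}.
\end{remark}

Section~\ref{sec:formulation} contains the definitions and the formal inheritance properties. In Section~\ref{sec:flows} we prove a vanishing theorem for flows and deduce that the conjecture passes to closed subgroups. The key cases are $\IR^2$ and the affine group of the line, which we treat in Section~\ref{sec:two}. In Section~\ref{sec:Lie} we reduce Theorems~\ref{the:main} and~\ref{the:td} to these two groups. The consequences for $K$- and $L$-theory are derived in Section~\ref{sec:KL}.

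\section{The Farrell-Jones Conjecture for locally compact groups}\label{sec:formulation}

All groups and spaces are second countable, locally compact and Hausdorff. The only exceptions are the leaf spaces of Section~\ref{sec:flows}, which have these properties locally. Subgroups are closed.

We write $\PR$ for the $(\infty,2)$-category of presentable stable $\infty$-categories and colimit preserving functors. A functor in $\PR$ is \emph{strong} if its right adjoint preserves colimits. A sequence $\cC'\to\cC\to\cC''$ of strong functors is \emph{exact} if the first functor is fully faithful and the second is its cofiber. Colimits of dualizable categories along strong functors are dualizable and are computed in $\PR$, see~\cite{Ef}.

\subsection{Review of sheaves}

Let $\Sh(Y)$ be the category of sheaves of spectra on $Y$. For locally closed $A\subseteq Y$ let $[A]$ be the constant sheaf on $A$ with value the sphere spectrum, extended by zero. We use proper base change and the following facts, see~\cite[Chapter~7]{HTT}, \cite[5.5.5]{HA}, \cite{Vo} and, for (S3), \cite[Section~4]{Ra}.

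\begin{enumerate}[(S1)]
\item We have $\Sh(Y)\otimes\Sh(Y')\simeq\Sh(Y\times Y')$, even if $Y'$ is an arbitrary topological space. The pairing $\Gamma_c(Y;F\otimes F')$ makes $\Sh(Y)$ self-dual, and the transpose of $f^*$ is $f_!$.
\item Every cosheaf of spectra on $Y$ has the form $U\mapsto\Gamma_c(U;F)$ for a unique sheaf $F$. If $Y$ is finite-dimensional, a sheaf with zero stalks is zero.
\item A $\Sh(Y)$-module is dualizable over $\Sh(Y)$ if and only if it is dualizable in $\PR$. The right adjoint of a strong $\Sh(Y)$-linear functor is $\Sh(Y)$-linear.
\item If $f\colon T\to Y$ is locally a projection $Y\times\IR^k\to Y$, then $f^*$ has a $\Sh(Y)$-linear left adjoint $f_\sharp$, which commutes with base change. If $T$ is open in $Y\times\IR^k$ with non-empty convex fibers, then $f^*$ is fully faithful. It is also fully faithful if $f$ is a proper map of finite-dimensional spaces with non-empty convex fibers.
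\end{enumerate}

We write $\otimes_Y$ for the tensor product over $\Sh(Y)$. For a $\Sh(Y)$-module $\cC$ and a map $T\to Y$ put $\cC(T):=\Sh(T)\otimes_Y\cC$. By (S1) we have $\Sh(T)\otimes_Y\Sh(T')\simeq\Sh(T\times_YT')$. By (S3), tensoring over $Y$ with a dualizable module preserves dualizability, strong functors and exact sequences. The categories $\cC(\{y\})$ are the \emph{fibers} of $\cC$.

\begin{lemma}\label{lem:fibers}
Let $Y$ be finite-dimensional. A strong linear functor between dualizable $\Sh(Y)$-modules is an equivalence if it is one on all fibers. In particular a dualizable module with zero fibers is zero.
\end{lemma}

\begin{proof}
Let $c$ be an object of a dualizable module $\cC$ with $[\{y\}]\otimes c=0$ for all $y$. For $\lambda\colon\cC\to\Sp$ in $\PR$, the cosheaf $U\mapsto\lambda([U]\otimes c)$ corresponds to a sheaf with zero stalks. Hence $\lambda(c)=0$. These functors $\lambda$ are jointly conservative, because $\cC$ is a retract of a compactly generated category. So $c=0$. Apply this to the cofibers of the unit and the counit, using (S3).
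\end{proof}

\subsection{Categories with group action}

For a $G$-space $Y$ we use the nerve of the action groupoid to define
\[
\PR_G(Y):=\lim_{[n]\in\Delta}\Mod_{\Sh(G^n\times Y)}(\PR),\qquad \PR_G:=\PR_G(\pt).
\]
The objects of $\PR_G$ are the comodules over the Hopf algebra $\Sh(G)$. By (S1) these are the modules over $\Sh(G)$ with the convolution product $*$. Every $G$-space $Y$ gives a commutative algebra $\Sh(Y)$ in $\PR_G$, and $\PR_G(Y)$ is its category of modules. Limits, colimits and tensor products are computed on underlying categories. For discrete $G$ we have $\PR_G=\mathrm{Fun}(BG,\PR)$.

Let $\Cat_G(Y)\subseteq\PR_G(Y)$ consist of the objects and morphisms which are dualizable, respectively strong, after forgetting the action. Put $\Cat_G:=\Cat_G(\pt)$. This is the category of \emph{dualizable $G$-categories}.

\begin{lemma}\label{lem:formal}
\begin{enumerate}[(i)]
\item\label{adj} If a morphism in $\PR_G(Y)$ has a $\Sh(Y)$-linear left or right adjoint after forgetting the action, then the adjunction lifts to $\PR_G(Y)$.
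\item\label{dual} Duality $\cC\mapsto\cC^\vee$ defines a covariant self-equivalence of $\Cat_G$ which preserves exact sequences. We have $\Sh(Y)^\vee\simeq\Sh(Y)$ for every $G$-space $Y$.
\item\label{ind} If $G\to G/H$ has local sections, then taking the fiber at the base point is an equivalence $\PR_G(G/H)\simeq\PR_H$. Its inverse yields a functor $\ind_H^G\colon\Cat_H\to\Cat_G$ which preserves exact sequences and filtered colimits and sends $\Sh(T)$ to $\Sh(G\times_HT)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{adj}) The $n$-th component of the morphism is a base change of the zeroth, and base change preserves adjunctions. So all components have adjoints, compatibly with the structure maps.

(\ref{dual}) An object which is dualizable in each component is dualizable in the limit. Send a morphism to the transpose of its right adjoint, which is equivariant by~(\ref{adj}). This is an involution. It preserves cofibers and fully faithful functors. The pairing in (S1) is equivariant, since~(\ref{adj}) applies to extension by zero and to proper direct images.

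(\ref{ind}) The functor $Y\mapsto\Mod_{\Sh(Y)}(\PR)$ satisfies descent for open covers. Indeed, the limit of a descent datum along the restriction functors is also its colimit along the extensions by zero, and hence commutes with base change. Therefore the groupoids $G\ltimes G/H$ and $H$ give equivalent limits. The remaining claims follow from (S3).
\end{proof}

Local sections exist if $G$ is a Lie group. They also exist if $G/H$ is zero-dimensional, by Michael's selection theorem~\cite{Mi}.

\subsection{The formulation of the conjecture}

\begin{definition}[Localizing invariant]
A \emph{localizing invariant} for $G$ is a functor $E\colon\Cat_G\to\Sp$ which preserves zero objects and filtered colimits and sends exact sequences to fiber sequences. For a $G$-space $Y$ we abbreviate $E(Y):=E(\Sh(Y))$.
\end{definition}

\begin{definition}[Continuous Farrell-Jones Conjecture]
The group $G$ satisfies the \emph{continuous Farrell-Jones Conjecture}, or \emph{cFJC}, if $E(\pt)=0$ for every localizing invariant $E$ such that $E(G/V)=0$ for all elementary subgroups $V\subseteq G$.
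\end{definition}

Coefficients are built in, because $E(-\otimes\cA)$ is a localizing invariant for each $\cA\in\Cat_G$. If $\cC\in\Cat_G(Y)$ and $U\subseteq Y$ is open and invariant, then $\cC(U)\to\cC\to\cC(Y\setminus U)$ is exact. Moreover $\cC(-)$ sends directed unions of open sets to colimits. We use both facts freely.

\subsection{Inheritance properties}

\begin{lemma}[Transitivity and extensions]\label{lem:trans}
\begin{enumerate}[(i)]
\item Suppose that $H\subseteq G$ satisfies the cFJC and that $G\to G/H$ has local sections. If $E(G/V)=0$ for all elementary $V\subseteq H$, then $E(G/H)=0$.
\item Let $p\colon G\to Q$ be a continuous epimorphism, where $G$ is a Lie group or $Q=G/G^0$. Suppose that $Q$ and the groups $p^{-1}(V)$, for all elementary $V\subseteq Q$, satisfy the cFJC. Then so does $G$.
\item If $p\colon G\to Q$ is a proper epimorphism and $Q$ satisfies the cFJC, then so does $G$.
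\end{enumerate}
\end{lemma}

\begin{proof}
For (i) apply the cFJC to $E\circ\ind_H^G$. For (ii) and (iii) apply it to $E\circ p^*$, whose value on $Q/V$ is $E(G/p^{-1}(V))$. This value vanishes by (i) in the first case. In the second case it vanishes because $p^{-1}(V)$ is elementary.
\end{proof}

\begin{lemma}[Transfer]\label{lem:transfer}
If $G$ acts continuously on a closed disc $X$, then $E(\pt)$ is a retract of $E(X)$.
\end{lemma}

\begin{proof}
Let $p\colon X\to\pt$. The functor $p^*$ is strong since $X$ is compact, and fully faithful since $X$ is contractible. As $X$ is locally contractible, $p^*$ has a left adjoint $p_\sharp$, which is automatically strong. By Lemma~\ref{lem:formal}(\ref{adj}) we get $p_\sharp p^*\simeq\id$ in $\Cat_G$.
\end{proof}

\section{Flows}\label{sec:flows}

In this section $H$ is a Lie group, $E$ is a localizing invariant for $H$, and $Y$ is a finite-dimensional $H$-space. We call $\cC\in\Cat_H(Y)$ \emph{orbitwise trivial} if $E(\cC(H/V))=0$ for every $H$-map $H/V\to Y$.

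\begin{theorem}[Foliated vanishing]\label{the:flow}
Let $p\colon\wt Y\to Y$ be a principal $\IR$-bundle on which $H$ acts by bundle automorphisms covering the action on $Y$. Suppose that the action on $\wt Y$ is proper.

Then $E(\cC)=0$ for every orbitwise trivial $\cC\in\Cat_H(Y)$.
\end{theorem}

\subsection{Hausdorff orbit spaces}

\begin{lemma}\label{lem:orbits}
Let $\cC$ be orbitwise trivial and $T$ an $H$-space over $Y$. Suppose that there is a map $\pi\colon T\to B$ to a finite-dimensional space whose non-empty fibers are the $H$-orbits. Then $E(\cC(T))=0$. This applies in particular if $T$ is finite-dimensional and the action on $T$ is proper.
\end{lemma}

\begin{proof}
The functor $U\mapsto E(\cC(\pi^{-1}U))$ on open subsets of $B$ preserves directed unions and satisfies Mayer-Vietoris. So it is a cosheaf. The corresponding sheaf has stalks $E(\cC(\pi^{-1}(b)))$. A closed orbit is homeomorphic to some $H/V$, so these stalks vanish and (S2) applies.

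The orbit space of a proper action of a Lie group on a finite-dimensional space is finite-dimensional, by the slice theorem and the corresponding fact for compact Lie groups~\cite{Pa1,Pa2}.
\end{proof}

\subsection{Breaking flow lines}\label{subsec:breaking}

Fix data as in Theorem~\ref{the:flow} and an orbitwise trivial $\cC$. The space $Z:=H\backslash\wt Y$ is finite-dimensional and carries a flow $\varphi_t$. We write $\wt A\subseteq\wt Y$ for the preimage of $A\subseteq Z$. Flow invariant subsets $A\subseteq Z$ correspond to $H$-invariant subsets of $Y$. If $A$ is also locally closed, we write $\cC|_A$ for the restriction of $\cC$.

Every non-fixed point of $Z$ lies in a \emph{local section}~\cite{Wh}. This is a locally compact subset $S$ such that the flow maps $S\times(-\delta,\delta)$ homeomorphically onto an open subset of $Z$ for some $\delta>0$.

For open $U\subseteq Z$ put $\wt U_y:=\wt U\cap p^{-1}(y)$. Let $q\colon\wt U\to\cL(U)$ be the quotient map which collapses each component of each $\wt U_y$. The map $q$ is open. The \emph{leaf space} $\cL(U)$ maps to $Y$ by a local homeomorphism, but need not be Hausdorff. We have $\cL(Z)=Y$.

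By (S4), applied locally on $\cL(U)$, and Lemma~\ref{lem:formal}(\ref{adj}), there is an exact sequence in $\Cat_H(Y)$
\[
\cN(U)\to\Sh(\wt U)\xrightarrow{q_\sharp}\Sh(\cL(U)),\qquad\cN(U):=\ker q_\sharp.
\]
Its formation commutes with taking fibers over $Y$. Extension by zero identifies $\cN(U)$ with a subcategory of $\Sh(\wt Y)$, which increases with $U$. For closed $B\subseteq Z$ we put
\[
\cK(B):=\cN(Z)/\cN(Z\setminus B),\qquad\text{and}\qquad n(U):=E(\cN(U)\otimes_Y\cC).
\]
The fiber of $\cK(B)$ at $y$ is zero unless $p^{-1}(y)$ meets $\wt B$. Since $E(\cC(\wt U))=0$ by Lemma~\ref{lem:orbits}, we get
\begin{equation}\label{eq:n}
\Sigma n(U)\simeq E(\cC(\cL(U))),\qquad\text{in particular}\qquad\Sigma n(Z)\simeq E(\cC).
\end{equation}

\begin{lemma}\label{lem:n}
\begin{enumerate}[(i)]
\item\label{n1} The functor $n$ sends directed unions to colimits.
\item\label{n2} The category $\cK(B)\otimes_Y\cC$ is orbitwise trivial for every closed $B$.
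\item\label{n3} If the flow line through each point of $U$ leaves $\overline U$, then $n(U)=0$.
\item\label{n4} If $z\in Z$ is not a fixed point, then $n(Z\setminus\{z\})\to n(Z)$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{n1}) The right orthogonal of $\cN(U)$ in $\Sh(\wt Y)$ consists of the sheaves whose restriction to $\wt U$ lies in the image of $q^*$. By base change and (S2), these are the sheaves which are locally constant on every $\wt U_y$. This condition is local in $U$. So $\cN(\bigcup U_i)$ is generated by the $\cN(U_i)$. It is their colimit because the inclusions are strong.

(\ref{n2}) Let $H/V\to Y$ be an $H$-map. By the exact sequences above it suffices to show $E(\cC(T))=0$ for $T=H/V\times_Y\wt U$ and for $T=H/V\times_Y\cL(U)$, where $U$ is any open set. The first space is proper and finite-dimensional. The second is $H\times_V\pi_0(\wt U_y)$, where $y$ is the image of the base point. It is thus a countable disjoint union of open orbits.

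(\ref{n3}) Let $u\in U$ and choose $t$ with $\varphi_tu\notin\overline U$. If $u$ is periodic, choose $t$ between zero and the minimal period. Then $\varphi_su\ne u$ for $0<s\le|t|$. Hence there is a local section $S\subseteq U$ through $u$ with
\[
\varphi_tS\cap U=\emptyset\qquad\text{and}\qquad\varphi_sS\cap S=\emptyset\quad\text{for }0<s\le|t|.
\]
A flow segment joining two distinct points of $\wt S$ has length greater than $|t|$, and so it leaves $\wt U$. Therefore $q$ maps $\wt S$ homeomorphically onto an open invariant subset of $\cL(U)$.

Countably many such sets cover $\cL(U)$. Their finite unions exhaust $\cL(U)$, and the successive differences are finite-dimensional proper $H$-spaces. Now use Lemma~\ref{lem:orbits} and~\eqref{eq:n}.

(\ref{n4}) We have to show $E(\cK(\{z\})\otimes_Y\cC)=0$. If $z$ is periodic, its flow line is closed and corresponds to a closed $H$-orbit in $Y$. By Lemma~\ref{lem:fibers} the category vanishes on the complement of this orbit, and~(\ref{n2}) gives the claim.

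Suppose that $z$ is not periodic. Let $O$ be a small open flow box around $z$. By~(\ref{n3}) we have $n(O)=n(O\setminus\{z\})=0$. So it suffices to show that
\[
\cN(O)/\cN(O\setminus\{z\})\to\cK(\{z\})
\]
is an equivalence. By Lemma~\ref{lem:fibers} we can check this over each $y\in Y$. The line $p^{-1}(y)\cong\IR$ contains at most one point over $z$. If it contains none, both fibers are zero.

Otherwise let $0$ be this point and $I$ its component in $\wt O_y$. For open $W\subseteq\IR$ put $\cN_W:=\ker(\Sh(W)\to\Sh(\pi_0W))$. The other components of $\wt O_y$ cancel in the quotient, so the functor in question is $\cN_I/\cN_{I\setminus0}\to\cN_\IR/\cN_{\IR\setminus0}$. It is obtained from
\[
\Sh(I)/\cN_{I\setminus0}\to\Sh(\IR)/\cN_{\IR\setminus0}
\]
by taking the kernels of the compatible functors $(-)_\sharp$ to $\Sp$. These two quotients are the categories of sheaves on $I$, respectively $\IR$, which are locally constant away from $0$. The right adjoint of the displayed functor is restriction from $\IR$ to $I$, and this is an equivalence.
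\end{proof}

\subsection{Induction over the dimension of the support}

We use three facts about non-empty finite-dimensional separable metrizable spaces, see~\cite{En,Mo}. The first is the countable closed sum theorem. The second is that $\dim(X\times[0,1])=\dim X+1$ for compact $X$, and hence for $\sigma$-compact $X$. The third concerns a subspace $M\subseteq X$: every point of $X$ has arbitrarily small open neighborhoods $D$ with $\dim(\partial D\cap M)<\dim M$.

\begin{proof}[Proof of Theorem~\ref{the:flow}]
The fixed set $Z_0$ of the flow is closed. The corresponding subset of $Y$ maps to $Z_0$, and the fibers are the $H$-orbits. So $E(\cC|_{Z_0})=0$ by Lemma~\ref{lem:orbits}. We may therefore assume that there are no fixed points.

Say that $\cC$ is \emph{carried} by a flow invariant $\sigma$-compact subset $M\subseteq Z$ if its fibers vanish outside the corresponding subset of $Y$. We can always take $M=Z$. We prove the theorem for all $Y$ and $\cC$ by induction over $\dim M$. If $M$ is empty, then $\cC=0$ by Lemma~\ref{lem:fibers}.

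For the induction step suppose that $x\in\pi_*n(Z)$ is non-zero. Since $E$ preserves filtered colimits, Zorn's Lemma gives a maximal open flow invariant subset $O_0$ such that $x$ does not come from $E(\cN(Z)\otimes_Y\cC|_{O_0})$. Replace $Z$ by $Z\setminus O_0$, and restrict $Y$, $\cC$, $M$ and $x$ accordingly. Then $x$ is still non-zero, but
\begin{equation}\label{eq:minimal}
\text{$x$ restricts to zero on every proper closed flow invariant subset of $Z$.}
\end{equation}

Choose $z\in Z$ and a local section $S$ through $z$. Since $M$ contains a copy of $(M\cap S)\times[0,1]$, we have $\dim(M\cap S)<\dim M$. Hence $z$ has arbitrarily small relatively compact open neighborhoods $D$ in $S$ such that the flow invariant $\sigma$-compact set
\[
M':=\varphi_\IR(\partial D\cap M)
\]
satisfies $\dim M'<\dim M$. The corresponding compact boxes $B=\varphi_{[-\epsilon,\epsilon]}(\overline D)$ form a neighborhood basis of $z$. By Lemma~\ref{lem:n}(\ref{n1}) and~(\ref{n4}) there is such a box for which $x$ is the image of a class $x'\in\pi_*n(Z\setminus B)$.

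Put $U:=Z\setminus B$, $O:=\varphi_\IR(D)$ and $A:=Z\setminus O$. Consider the maps
\[
n(U)\xrightarrow{\alpha}E(\cN(U)\otimes_Y\cC|_A)\xrightarrow{\beta}E(\cN(Z)\otimes_Y\cC|_A).
\]
The fiber of $\alpha$ is $n(U\cap O)$. Every flow line in $O$ meets $D$, which lies in the interior of $B$. So $n(U\cap O)=0$ by Lemma~\ref{lem:n}(\ref{n3}).

The cofiber of $\beta$ is $E(\cK(B)\otimes_Y\cC|_A)$. The category $\cK(B)\otimes_Y\cC|_A$ is orbitwise trivial by Lemma~\ref{lem:n}(\ref{n2}). It is carried by $M'$, because a flow line which meets $B$ and misses $D$ must meet $\partial D$. So the cofiber vanishes by the induction hypothesis.

Thus $\beta\alpha$ is an equivalence. It sends $x'$ to the restriction of $x$ to $A$, which is zero by~\eqref{eq:minimal}. Hence $x'=0$ and $x=0$, a contradiction. We conclude $n(Z)=0$, and the theorem follows from~\eqref{eq:n}.
\end{proof}

\subsection{Subgroups}

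Let $V$ be an elementary subgroup of a Lie group $G$, and let $V$ act on $\IR$ by translations through a proper homomorphism. Then $G\times_V\IR\to G/V$ is a principal $\IR$-bundle, and $G$ acts properly on its total space.

\begin{theorem}[Subgroups]\label{the:subgroups}
Let $G$ be a Lie group which satisfies the cFJC. Then every closed subgroup of $G$ satisfies the cFJC, and so does every group admitting a proper homomorphism to $G$.
\end{theorem}

\begin{proof}
Let $E$ be a localizing invariant for $H\subseteq G$ with $E(H/V')=0$ for all elementary $V'\subseteq H$. Let $V\subseteq G$ be elementary. If there is an $H$-map $H/V'\to G/V$, then $V'$ is elementary. So Theorem~\ref{the:flow} applies to $Y=G/V$ and $\cC=\Sh(Y)$ and gives $E(G/V)=0$. Now apply the cFJC for $G$ to the composite of $E$ with the restriction functor $\Cat_G\to\Cat_H$.

A proper homomorphism has closed image, so the last claim follows from Lemma~\ref{lem:trans}(iii).
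\end{proof}

\section{Two groups of dimension two}\label{sec:two}

\subsection{The plane}\label{subsec:plane}

\begin{proposition}\label{pro:plane}
The group $W=\IR^2$ satisfies the cFJC.
\end{proposition}

\begin{proof}
Suppose that $E(W)=0$ and $E(W/\ell)=0$ for all lines $\ell$ through the origin. We show $E(\pt)=0$.

The convolution product on $\Sh(W)$ is symmetric monoidal with unit $\mathbf 1=[\{0\}]$. Call a map $e\to\mathbf 1$ \emph{idempotent} if it induces an equivalence $e*e\to e$. The idempotents form a frame, see~\cite{Ao}: the meet of $e$ and $e'$ is $e*e'$, their join is the pushout of $e\leftarrow e*e'\to e'$, and directed joins are colimits. Each ideal $e*\Sh(W)$ is an object of $\Cat_W$. Its inclusion into $\Sh(W)$ is strong, with right adjoint $e*-$.

Let $S^1$ be the unit circle in the dual of $W$. For a non-empty open arc $I\subseteq S^1$ of length at most $\pi$ put
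\[
\gamma_I:=\{w\in W\mid\xi(w)\ge0\text{ for all }\xi\in I\},\qquad e_I:=[\gamma_I]\to\mathbf 1.
\]
The closed convex cone $\gamma_I$ is non-zero and contains no line. Put $e_\emptyset=0$. We claim
\begin{equation}\label{eq:meet}
e_I*e_J\simeq e_{I\cap J}.
\end{equation}
If $I$ meets $J$, then addition $\gamma_I\times\gamma_J\to\gamma_I+\gamma_J=\gamma_{I\cap J}$ is proper with convex fibers, which gives the claim. If not, there is $v\ne0$ in $\gamma_I\cap-\gamma_J$. The stalk of $e_I*e_J$ at $w$ is the compactly supported cohomology of $\gamma_I\cap(w-\gamma_J)$. This set meets each line parallel to $v$ in a closed half-line or not at all, so the stalk is zero. This proves~\eqref{eq:meet}, and the same argument shows that $e_I$ is idempotent.

If $I=I_1\cup I_2$ is a union of two overlapping arcs, then $\gamma_{I_1}\cap\gamma_{I_2}=\gamma_I$ and $\gamma_{I_1}\cup\gamma_{I_2}=\gamma_{I_1\cap I_2}$. Hence $e_I=e_{I_1}\vee e_{I_2}$. If $I$ is an increasing union of arcs $I_k$, then $\gamma_I=\bigcap\gamma_{I_k}$ and $e_I=\colim e_{I_k}$. Together with~\eqref{eq:meet} and the compactness of closed subarcs, this shows that
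\[
U\mapsto e_U:=\bigvee_{I\subseteq U}e_I
\]
preserves finite intersections and arbitrary unions of open subsets of $S^1$.

Put $\cD(U):=e_U*\Sh(W)$. Then $\cD$ preserves directed unions, and
\[
\cD(U)/\cD(U\cap U')\simeq\cD(U\cup U')/\cD(U').
\]
So $U\mapsto E(\cD(U))$ is a cosheaf. By (S2) there is a sheaf $\cE$ on $S^1$ with $E(\cD(U))\simeq\Gamma_c(U;\cE)$.

For a unit vector $v$ let $I_v:=\{\xi\mid\xi(v)>0\}$, so that $\gamma_{I_v}=\IR_{\ge0}v$. The cofiber of $e_{I_v}\oplus e_{I_{-v}}\to\mathbf 1$ is $\Sigma[\IR v]$. Convolution with it is $f^*f_\sharp$ for $f\colon W\to W/\IR v$. This gives an exact sequence
\[
\cD(I_v\sqcup I_{-v})\to\Sh(W)\to\Sh(W/\IR v).
\]
Hence $\Gamma_c(I_v;\cE)=0$ for all $v$. For a basis $v,v'$ the four arcs $I_{\pm v}$, $I_{\pm v'}$ cover $S^1$. So the cofiber of $e_{S^1}\to\mathbf 1$ is $\Sigma[\IR v]*\Sigma[\IR v']=\Sigma^2[W]$, and $\cD(S^1)\to\Sh(W)\to\Sp$ is exact. Thus $E(\pt)\simeq\Sigma\Gamma(S^1;\cE)$.

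Finally, pull $\cE$ back to $\Omega:=\{(v,\xi)\mid|v|=1,\ \xi\in I_v\}$ along $(v,\xi)\mapsto\xi$. This projection is a trivial bundle of open intervals, so $\Gamma_c(\Omega;\cE)\simeq\Sigma^{-1}\Gamma(S^1;\cE)$. On the other hand, the direct image with proper support along $(v,\xi)\mapsto v$ has stalks $\Gamma_c(I_v;\cE)=0$. Hence $\Gamma_c(\Omega;\cE)=0$ and $E(\pt)=0$.
\end{proof}

\subsection{The affine group of the line}

\begin{proposition}\label{pro:affine}
The group $P$ of maps $x\mapsto ax+b$ with $a>0$ satisfies the cFJC.
\end{proposition}

\begin{proof}
Suppose that $E(P/V)=0$ for all elementary $V$. Let $P$ act on $J:=[0,\infty)$ by $y\mapsto ay$, and diagonally on $X:=\IR\times J$. The space $X$ consists of a free orbit and an orbit whose stabilizer is the group of dilations. The orbit $(0,\infty)\subseteq J$ has the group of translations as stabilizer. Hence
\[
E(X)=0\qquad\text{and}\qquad E(J)\simeq E(\pt).
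\]
We will cut $\Sh(J)$ into two mutually dual halves and write one of them as a colimit of retracts of $\Sh(X)$.

\emph{Step 1: Retracts of $\Sh(X)$.}
For an integer $r\ge1$ define a $P$-invariant order on $X$ by
\[
(x',y')\le_r(x,y)\quad\Longleftrightarrow\quad|x-x'|\le r(y-y').
\]
Let $\dn_rQ$ be the set of points below some point of $Q$. If $Q$ is compact, open or convex, then so is $\dn_rQ$. Let $s$ and $t$ be the projections of the closed convex set $\{(u',u)\mid u'\le_ru\}$ to $u'$ and $u$. The map $t$ is proper. So $\rho_r:=t_*s^*$ is an endomorphism of $\Sh(X)$ in $\PR_P$. Restriction to the diagonal defines $\epsilon\colon\rho_r\to\id$.

If $Q$ is compact and convex, then $s\colon t^{-1}Q\to\dn_rQ$ is proper with non-empty convex fibers. Therefore
\begin{equation}\label{eq:rho}
\Gamma(Q;\rho_rF)\simeq\Gamma(\dn_rQ;F),
\end{equation}
and $\epsilon$ corresponds to restriction from $\dn_rQ$ to $Q$. Since $\dn_r\dn_rQ=\dn_rQ$, both $\epsilon\rho_r$ and $\rho_r\epsilon$ are equivalences on stalks. So $\rho_r$ is a colocalization onto the $P$-subcategory $\cS_r$ on which $\epsilon$ is an equivalence. In particular the inclusion $\cS_r\subseteq\Sh(X)$ is strong. We claim
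\begin{equation}\label{eq:open}
F\in\cS_r\quad\Longleftrightarrow\quad F(\dn_rO)\xrightarrow{\simeq}F(O)\text{ for all convex open }O\subseteq X.
\end{equation}
For ``$\Rightarrow$'' exhaust $O$ by compact convex sets and take the limit of~\eqref{eq:rho}. For ``$\Leftarrow$'' take the colimit over the convex neighborhoods of a point.

By~\eqref{eq:open}, $\cS_r$ is closed under limits. So the inclusion has a left adjoint, which is strong, and equivariant by Lemma~\ref{lem:formal}(\ref{adj}). Thus $\cS_r$ is a retract of $\Sh(X)$ in $\Cat_P$, and $E(\cS_r)=0$.

\emph{Step 2: Passage to the limit.}
We have $\dn_{r+1}\dn_rO=\dn_{r+1}O$, so~\eqref{eq:open} gives $\cS_{r+1}\subseteq\cS_r$. Put $\cS_\infty:=\bigcap_r\cS_r$. A limit in $\PR$ along right adjoints is the colimit along their left adjoints. Hence $\cS_\infty\simeq\colim_r\cS_r$ in $\Cat_P$, and $E(\cS_\infty)=0$.

The construction of Step~1 also applies to $J$ with its usual order. It gives a colocalization $\rho$ of $\Sh(J)$ with $(\rho F)_y=\Gamma([0,y];F)$. Its image $\cS$ consists of the sheaves with $F([0,\sup I))\simeq F(I)$ for all non-empty open intervals $I\subseteq J$.

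Let $f\colon X\to J$ be the projection. For non-empty convex open $O$ we have
\[
\bigcup_r\dn_rO=\IR\times[0,\sup f(O)).
\]
By~\eqref{eq:open}, a sheaf lies in $\cS_\infty$ if and only if restriction from this strip to $O$ is an equivalence for every such $O$. By (S4) we have $(f^*F)(O)\simeq F(f(O))$, so $f^*$ embeds $\cS$ into $\cS_\infty$. Conversely, let $F\in\cS_\infty$. Then the sections of $F$ over an open rectangle $I'\times I$ do not depend on $I'$. So $f^*f_*F\to F$ is an equivalence on stalks, and $f_*F\in\cS$. We conclude
\[
\cS\simeq\cS_\infty\qquad\text{and}\qquad E(\cS)=0.
\]

\emph{Step 3: Duality.}
Under the self-duality of $\Sh(J)$, the dual of $\Sh(J)/\cS$ is the annihilator of $\cS$. This is the kernel of the transpose of $\rho$. By (S1) it consists of the sheaves with $\Gamma_c([y,\infty);F)=0$ for all $y\ge0$.

This condition is equivalent to $\Gamma_c([0,y);F)=0$ for all $y>0$, since $\Gamma_c(J;F)$ is the colimit of these spectra. But $\Gamma_c([0,y);F)$ is the fiber of $(\rho F)_y\to F_y$. So the annihilator of $\cS$ is $\cS$ itself, and $\Sh(J)/\cS\simeq\cS^\vee$ in $\Cat_P$.

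By Lemma~\ref{lem:formal}(\ref{dual}), the functor $\cC\mapsto E(\cC^\vee)$ is a localizing invariant which satisfies the same hypothesis as $E$. Applying Step~2 to it gives $E(\cS^\vee)=0$. Hence $E(\pt)\simeq E(J)=0$.
\end{proof}

\section{Virtually connected Lie groups}\label{sec:Lie}

\begin{lemma}[Products]\label{lem:products}
If two Lie groups satisfy the cFJC, then so does their product.
\end{lemma}

\begin{proof}
Two applications of Lemma~\ref{lem:trans}(ii) reduce the claim to a product of two elementary groups. Such a product maps properly to $\IR^2$. Now use Proposition~\ref{pro:plane} and Theorem~\ref{the:subgroups}.
\end{proof}

\begin{lemma}[Abelian kernels]\label{lem:abelian}
Let $1\to A\to G\to Q\to1$ be an extension of Lie groups, where $A$ is abelian and $\pi_0(A)$ is finitely generated. If $Q$ satisfies the cFJC, then so does $G$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trans}(iii) we can divide out the maximal compact subgroup of $A$. Then $A\cong\IR^k\times\IZ^l$ is a cocompact subgroup of a vector space, to which the action of $Q$ extends. The group $G$ is closed in the pushout extension. By Theorem~\ref{the:subgroups} we may therefore assume that $A$ is a vector space. We use induction over $\dim A\ge1$.

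By Lemma~\ref{lem:trans}(ii) we may assume that $Q$ is elementary. Let $C\subseteq Q$ be a compact normal subgroup such that $Q/C$ is trivial, $\IZ$ or $\IR$. In continuous cohomology we have $H^2(Q;A)=H^2(Q/C;A^C)=0$. So $G=A\rtimes Q$.

Thus $G$ acts affinely on $A$, and the action extends to the disc $\overline A$ obtained by adding the sphere $\partial A$ of rays. Let $E$ vanish on all orbits with elementary stabilizer. Since $A=G/Q$, we have $E(\overline A)\simeq E(\partial A)$. By Lemma~\ref{lem:transfer} it remains to show $E(\partial A)=0$.

The action on $\partial A$ factors through $Q$, and $Q$ acts properly on $\partial A\times\IR$. Apply Theorem~\ref{the:flow} to $Q$ and to the composite of $E$ with $\Cat_Q\to\Cat_G$. It shows that we only need $E(G/(A\rtimes V))=0$ for all $V\subseteq Q$ fixing a ray. By Lemma~\ref{lem:trans}(i) it suffices to prove the cFJC for such a group $A\rtimes V$.

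If $\dim A=1$, then $V$ acts through a character $V\to\IR_{>0}$. As $V$ is elementary, this character is trivial or proper. Accordingly $A\rtimes V$ maps properly to $\IR^2$ or to $P$. We conclude by Propositions~\ref{pro:plane} and~\ref{pro:affine} and Theorem~\ref{the:subgroups}.

If $\dim A>1$, the ray spans a $V$-invariant line $A'$. Apply the induction hypothesis first to the kernel $A/A'$ and then to the kernel $A'$.
\end{proof}

\begin{proposition}\label{pro:GL}
The group $\GL_n(\IR)$ satisfies the cFJC.
\end{proposition}

\begin{proof}
We use induction over $n$. The non-zero positive semidefinite forms on $\IR^n$, up to scaling, form a closed disc. It is the union of finitely many locally closed $\GL_n(\IR)$-orbits, distinguished by the rank. By Lemma~\ref{lem:transfer} and Lemma~\ref{lem:trans}(i) it suffices to prove the cFJC for the stabilizers.

For a definite form the stabilizer is $O(n)\times\IR_{>0}$, which is elementary. For a form of rank $k<n$ it preserves the null space. It is therefore a closed subgroup of
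\[
\IR^{k(n-k)}\rtimes\bigl(\GL_k(\IR)\times\GL_{n-k}(\IR)\bigr).
\]
The claim follows from Lemmas~\ref{lem:products} and~\ref{lem:abelian} and Theorem~\ref{the:subgroups}.
\end{proof}

\begin{proposition}\label{pro:Lie}
A Lie group $G$ satisfies the cFJC if $\pi_0(G)$ does. This applies in particular if $\pi_0(G)$ is virtually cyclic.
\end{proposition}

\begin{proof}
The closures of the derived subgroups of the radical of $G^0$ form a finite series of normal subgroups of $G$ with connected abelian quotients. By Lemma~\ref{lem:abelian} we may assume that $G^0$ is semisimple. Its center is then discrete and finitely generated, so the same lemma allows us to assume that the center is trivial.

Let $\mathfrak g$ be the Lie algebra of $G$. The homomorphism $G\to\Aut(\mathfrak g)\times\pi_0(G)$ is injective and an isomorphism on identity components. Hence $G$ is a closed subgroup of $\GL(\mathfrak g)\times\pi_0(G)$. Now use Proposition~\ref{pro:GL}, Lemma~\ref{lem:products} and Theorem~\ref{the:subgroups}.

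A virtually cyclic group maps with finite kernel onto the trivial group, $\IZ$ or $D_\infty$, and so maps properly to $\GL_2(\IR)$. This gives the last claim.
\end{proof}

By the Gleason-Yamabe Theorem, an almost connected group has a largest compact normal subgroup, and the quotient is a virtually connected Lie group.

\begin{proof}[Proof of Theorem~\ref{the:main}]
The group $G$ maps properly to a virtually connected Lie group. Apply Proposition~\ref{pro:Lie} and Theorem~\ref{the:subgroups}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:td}]
By Lemma~\ref{lem:trans}(ii) we may assume that $G/G^0$ is elementary. Then $G$ has an open normal almost connected subgroup with cyclic quotient. The largest compact normal subgroup $C$ of this subgroup is normal in $G$. The quotient $G/C$ is a Lie group with virtually cyclic $\pi_0$. Apply Proposition~\ref{pro:Lie} and Lemma~\ref{lem:trans}(iii).
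\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions}]
Let $V\subseteq G$ be elementary. The category $\Sh(G/V)\otimes\cC$ lies over $G/V\times Y$ and is orbitwise trivial by assumption. Theorem~\ref{the:flow}, applied to the bundle $(G\times_V\IR)\times Y$, gives $E(\Sh(G/V)\otimes\cC)=0$. Now apply Theorem~\ref{the:main} to $E(-\otimes\cC)$.
\end{proof}

\section{Consequences for $K$- and $L$-theory}\label{sec:KL}

We use the following results of Efimov~\cite{Ef}. Every dualizable category $\cC$ has a natural exact resolution
\begin{equation}\label{eq:Calk}
\cC\to\Ind(\cC^{\omega_1})\to\Ind(\Calk\cC)
\end{equation}
by compactly generated categories, and the functor $\Calk$ preserves exact sequences. The formula $K(\cC):=\Omega K(\Calk\cC)$ extends non-connective $K$-theory to a localizing invariant of dualizable categories.

\subsection{Lie groups}

For $\cA\in\Cat_G$, the category $\cA^G$ of morphisms $\Sp\to\cA$ in $\PR_G$ is the limit of the cosimplicial category $\Sh(G^\bullet)\otimes\cA$. Let $G$ be a Lie group. By (S4) the coface functors have left adjoints, naturally in $\cA$. So $\cA^G$ is the colimit of a semisimplicial diagram of dualizable categories and strong functors.

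Hence $\cA^G$ is dualizable, and $(-)^G$ preserves colimits. Being a $2$-functor, it also preserves adjunctions, and hence strong functors and exact sequences. The equivalence in Lemma~\ref{lem:formal}(\ref{ind}) gives $(\Sh(G/H)\otimes\cA)^G\simeq\cA^H$, naturally in $\cA$.

\begin{proof}[Proof of Theorem~\ref{the:K}]
Define a localizing invariant by
\[
E(\cC):=\mathrm{cofib}\bigl(K((\cC\otimes\cA)^G)\to K((\cC\otimes\cB)^G)\bigr).
\]
Then $E(G/H)$ is the cofiber of $K(\cA^H)\to K(\cB^H)$. So the first claim follows from Theorem~\ref{the:main}.

For the second claim put $\Gamma:=\pi_0(G)$, and let $G_W\subseteq G$ be the preimage of a subgroup $W\subseteq\Gamma$. The category $(\Sh(\Gamma)\otimes\cA)^G$ is a dualizable $\Gamma$-category, and its homotopy orbits under $W$ are $\cA^{G_W}$. By~\eqref{eq:Calk}, the conjecture for $\Gamma$ extends from small to dualizable coefficients. Thus
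\[
K(\cA^G)\simeq\colim_{\Gamma/W}K(\cA^{G_W}),
\]
where the colimit runs over the orbits with virtually cyclic stabilizer. The same holds for $\cB$. The map $f$ is an equivalence on each term, by Proposition~\ref{pro:Lie} and Lemma~\ref{lem:trans}(i).
\end{proof}

\subsection{Discrete groups}

In this subsection ``small category'' means small idempotent complete stable $\infty$-category. Let $\Sp^\omega$ be the category of finite spectra.

\begin{lemma}\label{lem:small}
Let $\Gamma$ be a discrete group which satisfies the cFJC. Let $\Phi$ be a functor from small $\Gamma$-categories to spectra which preserves zero objects and filtered colimits and sends exact sequences to fiber sequences. If $\Phi(\bigoplus_{\Gamma/V}\Sp^\omega)=0$ for all $V\in\VCyc_I$, then $\Phi(\Sp^\omega)=0$.
\end{lemma}

\begin{proof}
By naturality,~\eqref{eq:Calk} is equivariant. The functor $E(\cC):=\Omega\Phi(\Calk\cC)$ sends exact sequences to fiber sequences. It agrees with $\Phi$ on compactly generated categories, because $\cC^{\omega_1}$ has an equivariant Eilenberg swindle. Applying $E$ to a filtered colimit of sequences~\eqref{eq:Calk} shows that it preserves filtered colimits. Now apply the cFJC to $E$.
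\end{proof}

For $L$-theory we use the Karoubi $L$-theory functor $\IL$ of~\cite{CDH}, evaluated on small categories with duality and their quadratic Poincar\'e structure. It sends exact sequences to fiber sequences, preserves filtered colimits, and vanishes on hyperbolic categories $\cB\times\cB^\op$. On bounded complexes over an additive category with involution it is $L^{\langle-\infty\rangle}$.

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
If $\Gamma$ is discrete in $L$ and $F$ is finite, then $\Gamma\wr F$ is discrete in the virtually connected Lie group $L\wr F$. So we can ignore wreath products. By Theorem~\ref{the:main}, $\Gamma$ satisfies the cFJC.

We begin with $K$-theory. Let $\mathcal F$ be $\VCyc_I$ or $\VCyc$. For a small $\Gamma$-category $\cM$ let $\Psi_K(\cM)$ be the cofiber of the assembly map
\[
\colim_{\Gamma/V,\ V\in\mathcal F}K(\cM_{hV})\to K(\cM_{h\Gamma}).
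\]
For bounded complexes over an additive $\Gamma$-category this is the usual assembly map, see the introduction of~\cite{BKW}. The functor $\Psi_K$ sends exact sequences to fiber sequences and preserves filtered colimits. It vanishes on categories induced from a subgroup $V\in\mathcal F$, since $E_{\mathcal F}(\Gamma)$ is $V$-contractible. For any small $\Gamma$-category $\cA$, Lemma~\ref{lem:small} applied to $\Psi_K(\cA\otimes-)$ now gives $\Psi_K(\cA)=0$.

For $L$-theory define $\Psi_L$ in the same way, using $\IL$ and $\VCyc$. It has the same properties and also vanishes on hyperbolic $\Gamma$-categories. Fix a small $\Gamma$-category $\cA$ with duality. For a small $\Gamma$-category $\cB$, equip $N\cB:=\cB\otimes\cB^\op$ with the duality which interchanges the factors, and put
\[
\Phi(\cB):=\Psi_L(\cA\otimes N\cB).
\]
Then $\Phi$ preserves filtered colimits, and $\Phi(\Sp^\omega)=\Psi_L(\cA)$.

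Let $\cB'\to\cB\to\cB''$ be exact. Let $\mathcal I\subseteq N\cB$ be the thick subcategory generated by $\cB'\otimes\cB^\op$ and $\cB\otimes\cB'^\op$. We obtain exact sequences of $\Gamma$-categories with duality
\[
\mathcal I\to N\cB\to N\cB'',\qquad N\cB'\to\mathcal I\to(\cB'\otimes\cB''^\op)\times(\cB''\otimes\cB'^\op).
\]
To see this, pass to Ind-completions, where the two factors of $N\cB$ give commuting colocalizations. The duality interchanges the two factors of the last term, so this term is hyperbolic. Hence $\Phi$ sends exact sequences to fiber sequences.

Finally let $\cB=\bigoplus_{\Gamma/V}\Sp^\omega$ with $V\in\VCyc_I$. Then $\cA\otimes N\cB$ is a sum of copies of $\cA$ indexed by pairs $(x,y)\in\Gamma/V\times\Gamma/V$, and the duality interchanges $(x,y)$ and $(y,x)$. So it is a sum of categories with duality induced from stabilizers of unordered pairs $\{x,y\}$. These stabilizers are virtually cyclic. Thus $\Phi(\cB)=0$, and Lemma~\ref{lem:small} gives $\Psi_L(\cA)=0$.
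\end{proof}

\end{document}
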